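\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{fullpage}
\usepackage[colorlinks=true,citecolor=blue,linkcolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newenvironment{note}{\par\smallskip\noindent\textbf{Note}:}{\par\smallskip}

\newcommand{\F}{\mathbb F}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cB}{\mathcal B}
\newcommand{\bits}{\{0,1\}}
\newcommand{\rank}{\operatorname{rank}}
\newcommand{\enc}{\operatorname{enc}}
\newcommand{\ov}{\overline}

\title{Superpolynomial Lower Bounds for Ideal Proofs\\ Written as General Circuits}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
If a polynomial belongs to an ideal for a low-degree reason, must this fact have a short proof? The proofs we consider are those of the Ideal Proof System (IPS) of Grochow and Pitassi. They are arithmetic circuits of any depth and degree, with arbitrary constants at unit cost. Li, Tzameret and Wang showed that a non-commutative formula fragment of IPS already captures Frege, and proposed to attack it with rank arguments.

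We prove superpolynomial lower bounds with no restriction on the circuit. We construct explicit systems $\cF$ of quadratic polynomials, with $m$ monomials and a distinguished variable $u$, such that:
\begin{itemize}
\item over every field, $u$ lies in the ideal of $\cF$ with cofactors of degree $o(\log m)$, and $u^2$ has an IPS derivation of linear size, but every IPS derivation of $u$ has size at least $m^{(\log m)^{1/42}}$;
\item over $\Z/4$, the system $\cF\cup\{u-2\}$ has IPS refutations (derivations of a nonzero constant), and they all obey the same lower bound, even if every univariate identity of the ring is an axiom. The analogous statement holds over $\Z/p^e$ for all $e\ge2$.
\end{itemize}
The bounds apply in particular to non-commutative IPS with commutator axioms. They use no unproved hypothesis. Their one deep ingredient is OpenAI's recent Euclidean Pricing Theorem. The hard systems are not CNFs, and no lower bound on Frege follows.
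\end{abstract}

\section{Introduction}

\subsection{Algebraic proof complexity}
The program of Cook and Reckhow \cite{CR79} asks for superpolynomial lower bounds on ever stronger proof systems. Algebraic proof systems are attractive for this purpose because their proofs are computations of polynomials. To show that $F_1=\dots=F_q=0$ entails $G=0$, one computes cofactors $g_j$ with $G=\sum_j g_jF_j$.

In the Ideal Proof System (IPS) of Grochow and Pitassi \cite{GP18} this computation may be any arithmetic circuit. IPS simulates Extended Frege, and a superpolynomial IPS lower bound for CNFs implies $\mathsf{VP}\ne\mathsf{VNP}$. The hope behind the definition runs in the other direction: lower bounds on arithmetic circuits should lead to lower bounds on proofs.

\subsection{Directions towards lower bounds}
Li, Tzameret and Wang \cite{LTW18} pursued this hope by passing to a model for which lower bounds were available. Their certificates are non-commutative formulas, and the commutators of the variables are added as axioms. They showed that this system simulates Frege and that, over $GF(2)$, Frege simulates it quasi-polynomially. Liu \cite{Liu26} has since made the second simulation polynomial. The proposal in \cite{LTW18} was to apply rank arguments in the style of Nisan \cite{Nis91} to all certificates of a statement, or to reduce from a polynomial already known to be hard.

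Two difficulties stand in the way. The commutator axioms let different parts of a certificate read the variables in different orders, so ranks across many partitions have to be compared. Also, a statement has many certificates, and all of them have to be hard. Later work, beginning with \cite{FSTW21}, obtained lower bounds by restricting the circuits.

In November 2026, Anthropic and OpenAI announced superpolynomial lower bounds for general arithmetic circuits; see the account in \cite{Raz26}. The Euclidean Pricing Theorem \cite{OAI26} behind some of these results compares ranks across different partitions, which deals with the first difficulty. Here we deal with the second, for derivations over fields and for refutations over $\Z/p^e$.

\subsection{Overview of results and proofs}

\subsubsection{Sketch}
Our statements say that every input of a branching program travels from the start node to a sink. Any certificate for such a statement has to record which inputs use which edges. It therefore computes the generating polynomial of the accepted inputs, and we construct a small program for which that polynomial is hard.

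\subsubsection{Some preliminaries: derivations and refutations}
A \emph{circuit} over a commutative ring $R$ has $+$ and $\times$ gates of fan-in two, and leaves labeled by variables or by arbitrary elements of $R$. Its \emph{size} is its number of nodes. Logarithms are to base two.

\begin{definition}[IPS \cite{GP18}]\label{def:ips}
An \emph{IPS derivation} of $G\in R[\ov z]$ from the axioms $F_1,\dots,F_q\in R[\ov z]$ is a circuit $C(\ov z,y_1,\dots,y_q)$ satisfying the formal identities
\[
C(\ov z,\ov 0)=0\qquad\text{and}\qquad C(\ov z,F_1(\ov z),\dots,F_q(\ov z))=G(\ov z).
\]
The $y_j$ are called \emph{placeholders}. An \emph{IPS refutation} is a derivation of a nonzero element of $R$.
\end{definition}

Over a field this is the usual notion of refutation. Over a ring it is the convention used for $\Z$ in \cite{AGHT20}. A system has a refutation exactly when it has no solution in any commutative ring containing $R$. Boolean axioms are not present unless they are listed.

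\subsubsection{Lower bounds for unrestricted IPS}

\begin{theorem}[First main theorem]\label{thm:field}
There are systems $\cF_\ell$ of polynomials of degree at most two with coefficients $\pm1$, each with a distinguished variable $u$, with the following properties. The system $\cF_\ell$ has $m=m_\ell\to\infty$ monomials in total and can be constructed in time $m^{O(1)}$. For all large $\ell$ and every field $\F$:
\begin{enumerate}
\item[(i)] $u$ lies in the ideal of $\cF_\ell$, with integer cofactors of degree at most $(\log m)^{0.8}$;
\item[(ii)] $u^2$ has an IPS derivation from $\cF_\ell$ of size $O(m)$;
\item[(iii)] every IPS derivation of $u$ from $\cF_\ell$ over $\F$ has size at least $m^{(\log m)^{1/42}}$. This remains true if $(z^2-z)^2$ is added as an axiom for every variable $z$.
\end{enumerate}
\end{theorem}

By (i) there is a derivation of size $m^{O((\log m)^{0.8})}$, so the true complexity is quasi-polynomial. Parts (ii) and (iii) show that IPS derivations cannot efficiently simulate even one use of the rule ``from $P^2$ infer $P$''.

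For refutations, call a polynomial an \emph{identity of $R$} if it vanishes at all points with coordinates in $R$. For example, $(z^2-z)^2$ and $2(z^2-z)$ are identities of $\Z/4$.

\begin{theorem}[Second main theorem]\label{thm:ring}
For all large $\ell$, every prime $p$ and every $e\ge2$, the system $\cF_\ell\cup\{u-p^{e-1}\}$ has an IPS refutation over $\Z/p^e$, and every such refutation has size at least $m^{(\log m)^{1/42}}$. This remains true if one adds as axioms any identities of $\Z/p^e$ that involve fewer than $e$ variables each. If $e\ge\log m$, arbitrary identities of $\Z/p^e$ may be added.
\end{theorem}

The proof system in Theorem~\ref{thm:ring} is strong. If we lift the constants of a refutation over $\Z/p$ and multiply it by $p^{e-1}$, we get a refutation over $\Z/p^e$. Hence, by \cite{GP18}, this system simulates Extended Frege on CNFs given with their Boolean axioms.

Both theorems carry over to the proof format of \cite{LTW18}. In \emph{non-commutative IPS}, the circuit $C$ and the identities in Definition~\ref{def:ips} are non-commutative, and all commutators $zz'-z'z$ are axioms.

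\begin{corollary}\label{cor:nc}
The lower bounds of Theorems~\ref{thm:field} and~\ref{thm:ring} hold for non-commutative IPS, whether the certificates are formulas or circuits.
\end{corollary}
\begin{proof}
Let the variables commute and set the placeholders of the commutators to zero. The result is a commutative derivation of no greater size.
\end{proof}

\begin{note}
These results fall short of the final goal of \cite{LTW18}, a lower bound on Frege. We can allow the squares of the Boolean axioms, but not the Boolean axioms themselves, which are part of the system in \cite{LTW18}. Nor do we get hard \emph{refutations over a field}: by Theorem~\ref{thm:field}(ii), the system $\cF_\ell\cup\{u-1\}$ is easy to refute. In Theorem~\ref{thm:ring} this shortcut is useless because $(p^{e-1})^2=0$.
\end{note}

The proof has four steps.

\textbf{Step 1: certificates are flows.} Given a branching program, we write one axiom for each edge. For each input, the multilinear coefficients of a certificate form a unit flow along the edges consistent with that input. The program is deterministic, so the flow is unique. A small certificate thus gives a small circuit for the polynomial of accepted inputs (Section~\ref{sec:flow}).

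\textbf{Step 2: compression.} A product of $k$ equality tensors, each with two legs, can be written as a short sum of terms of the following kind. Each term splits into two halves, each half holds one leg of every equality, and the halves are joined by only $r=o(k)$ new legs. The halves are explicit tensors $A_\gamma$ (Section~\ref{sec:compress}).

\textbf{Step 3: the halves are hard.} A small circuit for $A_\gamma$ would let us cut off about $k/r$ of the original legs at low rank. The Euclidean Pricing Theorem shows that this cannot happen in every term (Sections~\ref{sec:trees} and~\ref{sec:prices}).

\textbf{Step 4: a read-twice program.} We obtain all the $A_\gamma$ by substitution from the accepted inputs of one program that reads each register twice. Reading only twice is what makes $u^2$ easy to derive (Section~\ref{sec:main}).

\subsection{Comparison with previous work}
The unconditional IPS lower bounds in \cite{FSTW21,AF22,GHT22,HLT26} concern restricted certificates, such as read-once programs, multilinear formulas or circuits of constant depth. The method of hard multiples \cite{FSTW21,AF22} can be combined with stronger circuit lower bounds, but it uses axioms that are themselves hard to compute. Our axioms are sparse and quadratic.

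For general circuits, Alekseev, Grigoriev, Hirsch and Tzameret \cite{AGHT20} proved lower bounds conditional on conjectures of Shub and Smale. Santhanam and Tzameret \cite{ST21} derived from $\mathsf{VP}\neq\mathsf{VNP}$ a family of CNFs without short IPS refutations, but those CNFs are not known to be unsatisfiable. Alekseev's unconditional bound for polynomial calculus with extension variables \cite{Ale21} counts the bits of the coefficients, which are free here.

The ideals of Mayr and Meyer \cite{MM82} force doubly exponential cofactor degree, and hence large circuits. No such degree argument can work once each of the $n$ variables satisfies $(z^2-z)^2=0$, since the cofactors of low-degree polynomials can then be reduced to degree $O(n)$. To our knowledge, ours are the first unconditional superpolynomial bounds for general IPS on explicitly written systems that have low-degree certificates.

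We make no claim to a new circuit lower bound. The one in Section~\ref{sec:hard} is much weaker than those reported in \cite{Raz26}. We prove it because we need a hard polynomial of a particular form, and so that the paper depends on a single quoted theorem. Lemma~\ref{lem:price} is an application of OpenAI's two-site construction, as presented in \cite[Lemma~5.2]{Raz26}. Lemma~\ref{lem:two} combines the classical Pl\"ucker relation with a counting argument in the spirit of Alman and Williams \cite{AW17} and Hrube\v s \cite{Hru24}. Lemmas~\ref{lem:sml} and~\ref{lem:trees} are standard.

\section{Preliminaries}
We write $[E]$ for the indicator of a condition $E$.

\subsection{Tensors and set-multilinear polynomials}
A \emph{tensor} with $D$ \emph{legs} is a function $T:\Sigma_1\times\dots\times\Sigma_D\to\F$, where the $\Sigma_i$ are finite sets. For a set $X$ of legs, $\rank_X(T)$ is the rank of $T$ as a matrix, with rows indexed by the values of the legs in $X$ and columns by the values of the others.

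Leg $i$ has a block of variables $x_{i,b}$, for $b\in\Sigma_i$. We put $x^a=\prod_i x_{i,a_i}$ and identify $T$ with the polynomial $\sum_aT(a)x^a$. For a polynomial $g$ and a set $S$ of blocks, $g_S$ is the part of $g$ whose monomials consist of exactly one variable from each block in $S$ and nothing else. In particular $g_\emptyset$ is the constant term. When $S$ is the set of all blocks, $g_S$ is the \emph{set-multilinear part} of $g$.

\begin{lemma}[cf.~\cite{NW96}]\label{lem:sml}
If a polynomial in $D$ blocks has a circuit of size $s$, then its set-multilinear part has a circuit of size at most $2\cdot3^Ds$.
\end{lemma}
\begin{proof}
Compute $g_S$ for every node $g$ and every $S$, using $(g+h)_S=g_S+h_S$ and $(gh)_S=\sum_{S'\subseteq S}g_{S'}h_{S\setminus S'}$. There are $3^D$ pairs $S'\subseteq S$.
\end{proof}

\subsection{Euclidean prices}
A \emph{placed tensor} is a tensor with a point of $\R^k$ attached to each leg. Several legs may share a point. A \emph{wire of dimension $q$} is the $q\times q$ identity matrix, regarded as a tensor with two legs. We quote the following theorem in the formulation of Raz \cite[Definition~4.6 and Theorem~2]{Raz26}.

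\begin{theorem}[Euclidean Pricing Theorem \cite{OAI26}]\label{thm:price}
For every field $\F$ and every $k$, there is a function $H$ from tensors over $\F$ placed in $\R^k$ to $\{-\infty\}\cup\R_{\ge0}$ with the following properties.
\begin{enumerate}
\item $H(T\otimes U)=H(T)+H(U)$ for placed tensors with disjoint sets of legs.
\item Applying a linear map jointly to the legs at one point does not increase $H$. The target of the map may be $\F$, in which case those legs are removed.
\item A wire of dimension $q$ between the points $v$ and $w$ has $H=\|v-w\|\log q$.
\item If $T_1,\dots,T_\mu$ have the same format and placement, and occupy the set of points $S$, then
\[
H\Big(\sum_jT_j\Big)\le\max_jH(T_j)+\delta(S)\log\mu .
\]
Here $\delta(S)=\sqrt{2\pi}\;\mathbb E\max_{v\in S}\langle g,v\rangle$, for a standard Gaussian vector $g$.
\end{enumerate}
\end{theorem}

If $S$ lies in the unit ball, then $\delta(S)\le\sqrt{2\pi}\,\mathbb E\|g\|\le\sqrt{2\pi k}$.

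\section{Certificates compute the accepted inputs of a program}\label{sec:flow}

\subsection{The axioms of a program}

\begin{definition}[Read-twice program]
A \emph{read-twice program} $\cB$ has \emph{registers} $1,\dots,d$ with finite alphabets $\Sigma_1,\dots,\Sigma_d$. It has \emph{nodes} arranged in layers $1,\dots,2d$, and two \emph{sinks}, $\mathsf{accept}$ and $\mathsf{reject}$. Layer $1$ consists of the start node $v_0$. Layer $j$ reads a register $i_j$, and each register is read by exactly two layers.

For a node $v$ in layer $j$ put $i(v)=i_j$. For each $b\in\Sigma_{i(v)}$, the node $v$ has a successor $v\cdot b$, which lies in layer $j+1$, or is a sink if $j=2d$.
\end{definition}

For an input $a\in\prod_i\Sigma_i$ we abbreviate $v\cdot a_{i(v)}$ to $v\cdot a$. The input determines a path from $v_0$ to a sink. Define
\[
\Theta_\cB=\sum_{a\text{ accepted}}x^a,\qquad\qquad L_i=\sum_{b\in\Sigma_i}x_{i,b}.
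\]
Besides the $x_{i,b}$, take a variable $c_v$ for each node, and variables $u_1,\dots,u_d$. Write $c_{\mathsf{accept}}=c_{\mathsf{reject}}=0$, $u_0=c_{v_0}$ and $u=u_d$. The system $\cF(\cB)$ consists of
\begin{align*}
f_{v,b}&=x_{i(v),b}\,(c_v-c_{v\cdot b})&&\text{for each node $v$ and each }b\in\Sigma_{i(v)},\\
E_i&=u_i-u_{i-1}L_i&&\text{for }i=1,\dots,d.
\end{align*}
The $E_i$ only make $u$ a name for $h=c_{v_0}L_1\cdots L_d$. Indeed,
\begin{equation}\label{eq:name}
u-h=\sum_{i=1}^dE_i\,L_{i+1}\cdots L_d .
\end{equation}

\subsection{Upper bounds}

\begin{lemma}\label{lem:upper}
Suppose that $\cF(\cB)$ has $m$ monomials. Over $\Z$, the variable $u$ lies in the ideal of $\cF(\cB)$ with cofactors of degree less than $d$, and $u^2$ has an IPS derivation of size $O(m)$.
\end{lemma}
\begin{proof}
For an input $a$, telescoping along its path gives
\[
x^ac_{v_0}=\sum_{v\text{ on the path}}\frac{x^a}{x_{i(v),a_{i(v)}}}\;f_{v,a_{i(v)}} .
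\]
The sum of the left sides over all $a$ is $h$. Together with \eqref{eq:name}, this proves the first claim.

For the second, let $\Lambda_j=\prod_{j'\ge j}L_{i_{j'}}$, with $\Lambda_{2d+1}=1$. For $v$ in layer $j$ we have
\[
c_v\Lambda_j=\sum_{b\in\Sigma_{i(v)}}\Big(f_{v,b}\,\Lambda_{j+1}+x_{i(v),b}\cdot c_{v\cdot b}\Lambda_{j+1}\Big).
\]
Working backwards from the sinks, this derives every $c_v\Lambda_j$ with $O(1)$ gates per edge. In particular it derives $c_{v_0}\Lambda_1=c_{v_0}\prod_iL_i^2$. Finally, $u^2=(u+h)(u-h)+c_{v_0}\cdot c_{v_0}\Lambda_1$.
\end{proof}

\subsection{Extracting the accepted inputs}
Call a polynomial in the variables $\ov z=(\ov x,\ov c,\ov u)$ \emph{inert} if it contains no multilinear monomial of degree at most $d+1$. The monomial $1$ counts as multilinear. For example, $(z^2-z)^2$ is inert.

The next lemma is phrased so as to serve both main theorems.

\begin{lemma}[Extraction]\label{lem:extract}
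Let $\F$ be a field and let $\cG$ be a list of inert polynomials over $\F$. Let $C(\ov z,\ov y,y_*)$ be a circuit of size $s$, where $\ov y$ are placeholders for $\cF(\cB)$ and $\cG$. Assume that
\[
C(\ov z,\ov0,0)=0,\qquad C(\ov z,\cF(\cB),\cG,u)=0,
\]
and that the coefficient $\lambda$ of the monomial $y_*$ in $C$ is nonzero. Then $\Theta_\cB$ has a circuit over $\F$ of size at most $3^{d+3}s$.
\end{lemma}

\begin{proof}
Let $Q$ be the quotient of $\F[\ov x,\ov c]$ by all monomials $x_{i,b}x_{i,b'}$ and $c_vc_w$, squares included. The monomials having at most one variable from each register and at most one $c$-variable form a basis of $Q$. All monomials of degree above $d+1$ vanish in $Q$.

Let $\pi:\F[\ov z]\to Q$ be the homomorphism that sends each $x$- and $c$-variable to its class, and sends $u_i$ to $c_{v_0}L_1\cdots L_i$. The image of every variable has square zero and no constant term. Hence $\pi$ kills every inert polynomial. It also kills the $E_i$, and $\pi(u)=h$.

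\smallskip\noindent\textit{A linear identity.}
Let $g_{v,b}(\ov x)$ be the coefficient of $y_{v,b}$ in the part of $C$ that is linear in the placeholders, with $\ov c$ and $\ov u$ set to zero. Apply $\pi$ to the identity $C(\ov z,\cF(\cB),\cG,u)=0$. Each placeholder is then replaced by an element of the ideal $(\ov c)\subseteq Q$, whose square is zero. So only the terms linear in the placeholders survive, and in their coefficients we may set $\ov c=\ov u=0$. Moreover, $h$ is annihilated by every variable in $Q$. We obtain
\begin{equation}\label{eq:linear}
\sum_{v,b}g_{v,b}\,f_{v,b}=-\lambda h\qquad\text{in }Q.
\end{equation}

\noindent\textit{The flow is unique.}
Fix an input $a$. Let $\varphi_a(v)$ be the coefficient of $x^a$ in $x_{i(v),a_{i(v)}}\,g_{v,a_{i(v)}}$. If $b\ne a_{i(v)}$, then $x_{i(v),b}\,g_{v,b}$ does not contain $x^a$. Comparing the coefficients of the basis elements $x^ac_w$ in \eqref{eq:linear} therefore gives
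\begin{equation}\label{eq:flow}
\sum_v\varphi_a(v)\,(c_v-c_{v\cdot a})=-\lambda c_{v_0}.
\end{equation}
The linear forms $c_v-c_{v\cdot a}$ are triangular with respect to the layers, so they are linearly independent. Thus \eqref{eq:flow} has at most one solution. By telescoping, that solution is
\[
\varphi_a(v)=-\lambda\cdot[v\text{ is on the path of }a].
\]

\noindent\textit{The circuit.}
Take a new variable $\zeta$, forming a block of its own. In $C$, substitute $\zeta x_{i(v),b}$ for $y_{v,b}$ whenever $v\cdot b=\mathsf{accept}$. Set all other placeholders, and $\ov c$ and $\ov u$, to zero. The resulting circuit has size at most $3s$, and its coefficient of $\zeta x^a$ is
\[
\sum_{v:\ v\cdot a=\mathsf{accept}}\varphi_a(v)=-\lambda\cdot[a\text{ is accepted}].
\]
So its set-multilinear part in the $d+1$ blocks is $-\lambda\zeta\,\Theta_\cB$. Apply Lemma~\ref{lem:sml} and set $\zeta=-1/\lambda$.
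\end{proof}

\section{Compressing equalities yields hard tensors}\label{sec:hard}
From now on we use the parameters
\begin{equation}\label{eq:param}
k=2^\ell,\qquad N=6^\ell,\qquad M_i=11^i\,6^{\ell-i}\quad(0\le i\le\ell),\qquad r=\lceil M_\ell/N\rceil,\qquad t=\frac{k}{2r}.
\end{equation}
Thus $M_0=N$ and $M_{i+1}=\frac{11}6M_i$, and $M_i$ is divisible by $6$ for $i<\ell$. Also $r\le k$ and $t\ge\frac14(12/11)^\ell$.

\subsection{The compression}\label{sec:compress}
Say that an integer-valued function $\alpha$ on bit strings has a \emph{description of size $g$} if there is a Boolean circuit with $g$ nodes, inputs included, and two outputs $\mathsf{ok}$ and $\mathsf{sign}$, such that
\[
\alpha(\xi)=\sum_{\omega}\mathsf{ok}(\xi,\omega)\,(-1)^{\mathsf{sign}(\xi,\omega)} .
\]
The sum ranges over all values of some auxiliary input bits $\omega$. The description sizes of a product add up, with $O(1)$ further gates per factor. Summing over some of the arguments costs nothing.

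\begin{lemma}[Two equalities]\label{lem:two}
Let $M$ be a positive multiple of $6$. There are functions $\alpha_1,\dots,\alpha_4:\bits^M\times\bits^M\times\bits^{11M/6}\to\Z$, with efficiently constructible descriptions of size $O(M\log^3M)$, such that for all $a,b,a',b'\in\bits^M$,
\[
[a=a'][b=b']=\sum_\beta\alpha_1(a,b,\beta)\,\alpha_2(a',b',\beta)+\sum_\beta\alpha_3(a,b',\beta)\,\alpha_4(a',b,\beta).
\]
\end{lemma}

\begin{proof}
For single bits we have
\begin{equation}\label{eq:plucker}
[a=a'][b=b']=(a-b)(a'-b')+[a=b'][a'=b].
\end{equation}
Multiply \eqref{eq:plucker} over the $M$ positions and expand. Let $P_1$ collect the terms that choose the first summand in at least $M/2$ positions. Let $P_2$ collect the remaining terms, which choose the second summand in more than $M/2$ positions.

We treat $P_1$ and $P_2$ together. In each case the four bits at a position are split into two pairs, $\xi$ and $\xi'$, as follows:
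\[
\begin{array}{c|ccccc}
 &\xi&\xi'&\phi_0(\xi)&\eta(\xi')&U\text{ is \emph{large} if}\\\hline
P_1&(a,b)&(a',b')&a-b&a'-b'&|U|\ge M/2\\
P_2&(a,b')&(a',b)&[a=b']&[a'=b]&|U|>M/2
\end{array}
\]
The frequently chosen summand is $\phi_0(\xi)\eta(\xi')$. For fixed $\xi'$, the other summand is $\pm1$ at one value of $\xi$ and zero elsewhere.

The function $\phi_0$ is $\pm1$ at two points of $\bits^2$ and zero elsewhere. Discard one of these two points, and let $\phi_1,\phi_2,\phi_3$ be the indicators of the remaining three points of $\bits^2$. The indicator of any point is a combination of $\phi_0,\dots,\phi_3$ with coefficients in $\{0,\pm1\}$. So the other summand equals $\sum_{i=0}^3\phi_i(\xi)\psi_i(\xi')$, where the $\psi_i$ take values in $\{0,\pm1\}$. For $P\in\{P_1,P_2\}$ we get
\begin{equation}\label{eq:expand}
P=\sum_{w\in\{0,1,2,3\}^M}\Big(\prod_{j=1}^M\phi_{w_j}(\xi_j)\Big)
\Big(\sum_{\substack{U\subseteq w^{-1}(0)\\U\text{ large}}}\ \prod_{j\in U}\eta(\xi'_j)\prod_{j\notin U}\psi_{w_j}(\xi'_j)\Big).
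\end{equation}

Only words $w$ with at least $M/2$ zeros contribute. Encode such a word in two parts. First use $M$ bits to mark its zeros. Then list its nonzero symbols in order, pad the list with ones to length $M/2$, and write each triple of symbols with five bits, which is possible since $3^3\le2^5$. This defines an injective map $\enc$ into $\bits^{11M/6}$.

For $\beta=\enc(w)$, let the two required functions be the two parenthesized factors in \eqref{eq:expand}. For other $\beta$, let them be zero. This gives $\alpha_1,\alpha_2$ from $P_1$ and $\alpha_3,\alpha_4$ from $P_2$.

To describe these functions, take $w$ as auxiliary input, together with $U$ in the case of the second factor. The circuit checks the conditions on $w$ and $U$, checks that $\enc(w)=\beta$, and multiplies $M$ numbers in $\{0,\pm1\}$. To compute $\enc$, it sorts the positions $j$ by the key $([w_j=0],j)$. Batcher's network \cite{Bat68} does this with $O(M\log^2M)$ comparators on $O(\log M)$ bits each.
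\end{proof}

We now arrange these functions in a tree. Consider the complete binary tree of height $i\le\ell$, and a labeling $\gamma$ of its internal nodes by $\{1,2,3,4\}$. A node $\nu$ of height $j$ carries a string $\beta_\nu\in\bits^{M_j}$. Given the strings $a_1,\dots,a_{2^i}$ at the leaves and the string $\beta$ at the root, put
\[
A_\gamma(a_1,\dots,a_{2^i},\beta)=\sum\ \prod_{\nu\text{ internal}}\alpha_{\gamma(\nu)}(\beta_{\mathrm{left}(\nu)},\beta_{\mathrm{right}(\nu)},\beta_\nu),
\]
where the sum is over the strings at all other nodes. For $i=0$ put $A_\gamma(a_1,\beta)=[a_1=\beta]$.

Let $T$ be the tensor $\prod_{j=1}^k[a_j^+=a_j^-]$, whose $2k$ legs $j^{\pm}$ range over $\bits^N$. A \emph{transversal} is a set $J$ containing exactly one of $j^+,j^-$ for each $j$. We write $a_J$ for the list of the values of its legs, ordered by $j$.

\begin{lemma}[Many equalities]\label{lem:many}
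The tensor $T$ is a sum of $2^{k-1}$ tensors of the form
\begin{equation}\label{eq:term}
\sum_{\beta\in\bits^{M_\ell}}A_\gamma(a_J,\beta)\,A_{\gamma'}(a_{J^c},\beta),
\end{equation}
where $J$ is a transversal and $\gamma,\gamma'$ are labelings of the tree of height $\ell$.
\end{lemma}
\begin{proof}
We prove the corresponding statement for $2^i$ equalities, with $2^{2^i-1}$ terms, by induction on $i$. For $i=0$ it says that $[a^+=a^-]=\sum_\beta[a^+=\beta][a^-=\beta]$.

For the induction step, multiply a term for the first $2^i$ equalities by a term for the next $2^i$. Suppressing the leaf arguments, the product has the form
\[
\sum_{a,a',b,b'\in\bits^{M_i}}A_1(a)\,A_1'(a')\,A_2(b)\,A_2'(b')\,[a=a'][b=b'] .
\]
Lemma~\ref{lem:two} turns this into two terms of the required form. In the first, $\alpha_1$ joins $A_1$ to $A_2$, and $\alpha_2$ joins $A_1'$ to $A_2'$. In the second, $\alpha_3$ joins $A_1$ to $A_2'$, and $\alpha_4$ joins $A_1'$ to $A_2$.
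\end{proof}

From now on $\gamma$ labels the tree of height $\ell$. Cut the root string $\beta$ into $r$ pieces of at most $N$ bits. Then $A_\gamma$ is a tensor with $k$ \emph{primary} legs, the leaves, and $r$ \emph{bond} legs, the pieces of $\beta$.

\subsection{Small circuits cut off many primary legs}\label{sec:trees}
A \emph{shape} on a set of legs is an unordered rooted full binary tree whose leaves are those legs. There are at most $(2D)^D$ shapes on $D$ legs. For a node $\nu$ of a shape, $S_\nu$ denotes the set of leaves below $\nu$.

\begin{lemma}\label{lem:trees}
If a tensor $f$ has a circuit of size $s$, then $f=\sum_\tau f^\tau$, where $\tau$ ranges over the shapes on its legs, and $\rank_{S_\nu}(f^\tau)\le s$ for every node $\nu$ of $\tau$.
\end{lemma}
\begin{proof}
We define a tensor $g^\tau$ for each node $g$ of the circuit and each shape $\tau$ on a nonempty set of legs. If $\tau$ is a single leaf $i$, put $g^\tau=g_{\{i\}}$. If $\tau$ has subtrees $\tau_1$ and $\tau_2$, put $g^\tau=0$ at the leaves of the circuit, and put
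\[
(g+h)^\tau=g^\tau+h^\tau,\qquad
(gh)^\tau=g_\emptyset h^\tau+g^\tau h_\emptyset+g^{\tau_1}h^{\tau_2}+g^{\tau_2}h^{\tau_1}.
\]
By induction on the circuit, $g_S$ is the sum of the $g^\tau$ over the shapes $\tau$ on $S$.

Let $W_\tau$ be the span of the $g^\tau$ over all nodes $g$, so that $\dim W_\tau\le s$. Another induction on the circuit gives $W_\tau\subseteq W_{\tau_1}\otimes W_{\tau_2}$. Hence, if $\tau'$ is the subtree of $\tau$ at $\nu$, then $f^\tau$ lies in the tensor product of $W_{\tau'}$ with the space of the remaining legs.
\end{proof}

\begin{lemma}\label{lem:cut}
In Lemma~\ref{lem:trees}, suppose that $f$ has $k$ primary legs and $r\ge1$ bond legs. Then for every $\tau$ there is a set $X$ of at least $k/(2r)$ legs, all primary, with $\rank_X(f^\tau)\le s^2$.
\end{lemma}
\begin{proof}
Mark the nodes $\nu$ of $\tau$ for which $S_\nu$ contains a bond leg. There are $r$ marked leaves, and $r-1$ nodes with two marked children. The nodes with exactly one marked child form maximal chains. Each chain lies directly above one of those $2r-1$ nodes, so there are fewer than $2r$ chains.

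Every primary leg lies in the unmarked subtree of a node of some chain. So some chain has at least $k/(2r)$ primary legs hanging from it. Let $X$ be the set of these legs. Then $X=S_\nu\setminus S_{\nu'}$, where $\nu$ is the top node of the chain and $\nu'$ is the marked child of its bottom node.

By Lemma~\ref{lem:trees}, $f^\tau$ is supported on a subspace $W'$ of dimension at most $s$ on the legs $S_{\nu'}$. It is also supported on a subspace $W$ of dimension at most $s$ on the legs outside $S_\nu$. These two sets of legs are disjoint, and together they form the complement of $X$. So $\rank_X(f^\tau)\le\dim(W\otimes W')\le s^2$.
\end{proof}

\subsection{Pricing the terms}\label{sec:prices}

\begin{lemma}\label{lem:price}
Let $t\ge2$ and $\rho\ge1$. Suppose that $T=T_1+\dots+T_\mu$ over a field, where $\sqrt{2\pi k}\,\log\mu\le N/4$. Suppose also that for each $i$ there is a subset $X_i$ of a transversal with $|X_i|\ge t$ and $\rank_{X_i}(T_i)\le\rho$. Then $\log\rho\ge N\sqrt t/4$.
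\end{lemma}
\begin{proof}
Let $\mathbf e_1,\dots,\mathbf e_k$ be an orthonormal basis of $\R^k$, and place the leg $j^\pm$ at $\pm\mathbf e_j$. Then $T$ consists of $k$ wires of dimension $2^N$ and length $2$. By Theorem~\ref{thm:price}, $H(T)=2kN$.

Fix a nonzero $T_i$. Let $n=|X_i|$, and let $o$ be the centroid of the points of $X_i$. These points are orthonormal, since $X_i$ lies in a transversal. Therefore $\|o\|=1/\sqrt n$, and each of them is at distance $\sqrt{1-1/n}\le1-\frac1{2n}$ from $o$.

Take the tensor product of the following wires:
\begin{itemize}
\item a wire of dimension $2^N$ from $o$ to the point of each leg in $X_i$;
\item a wire of dimension $2^N$ from the origin to the point of each other leg;
\item a wire of dimension $\rank_{X_i}(T_i)$ from $o$ to the origin.
\end{itemize}
A rank factorization of $T_i$ across $X_i$ has two factors. Apply them as linear functionals at $o$ and at the origin. The result is $T_i$. By properties 1--3 of $H$,
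\[
H(T_i)\le n\Big(1-\frac1{2n}\Big)N+(2k-n)N+\frac{\log\rho}{\sqrt n}\le2kN-\frac N2+\frac{\log\rho}{\sqrt t}.
\]
Property 4 now gives $2kN\le2kN-\frac N2+\frac{\log\rho}{\sqrt t}+\frac N4$.
\end{proof}

\begin{theorem}\label{thm:hard}
For all large $\ell$ and every field, some $A_\gamma$ requires circuits of size at least $2^{N\sqrt t/8}$.
\end{theorem}
\begin{proof}
Suppose that every $A_\gamma$ has a circuit of size $s$. In each term \eqref{eq:term}, replace $A_\gamma$ by $\sum_\tau A_\gamma^\tau$ as in Lemma~\ref{lem:trees}. Since $k+r\le2k$, this writes $T$ as a sum of $\mu\le2^k(4k)^{2k}$ tensors of the form
\[
\sum_\beta A^\tau_\gamma(a_J,\beta)\,A_{\gamma'}(a_{J^c},\beta).
\]
Each of them arises from $A_\gamma^\tau$ by a linear map on the bond legs. By Lemma~\ref{lem:cut}, it therefore has rank at most $s^2$ across some set $X\subseteq J$ with $|X|\ge t$.

We have $\sqrt{2\pi k}\log\mu=O(2^{3\ell/2}\ell)=o(N)$. So Lemma~\ref{lem:price} applies and gives $2\log s\ge N\sqrt t/4$.
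\end{proof}

\section{Unrestricted IPS requires superpolynomial size}\label{sec:main}

\subsection{One program for all the hard tensors}

\begin{lemma}\label{lem:program}
For large $\ell$ there is a read-twice program $\cB_\ell$, constructible in time $2^{O(N)}$, such that:
\begin{enumerate}
\item it has $d=O(4^\ell\ell^6)$ registers;
\item the number $m$ of monomials in $\cF(\cB_\ell)$ satisfies $2^N\le m\le2^{8N}$;
\item every $A_\gamma$ is obtained from $\Theta_{\cB_\ell}$ by substituting $0$, $1$ or $-1$ for some variables.
\end{enumerate}
\end{lemma}
\begin{proof}
Regard $A_\gamma(a_1,\dots,a_k,\beta)$ as a function of $\gamma$ as well, with two bits for each label. By Lemma~\ref{lem:two}, this function has a description of size
\[
\sum_{i<\ell}2^{\ell-i}\cdot O(M_i\log^3M_i)=O(kN\ell^3),
\]
because $2^{\ell-i}M_i=kN(11/12)^i$. Let $\mathcal D$ be the Boolean circuit of this description. At the cost of a constant factor, we may assume that it has fan-in and fan-out at most two, and that its outputs are gates.

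\smallskip\noindent\textit{Bits and constraints.}
Take one \emph{bit} for each node of $\mathcal D$. Take the following \emph{constraints}: for each gate, that it is evaluated correctly; that $\mathsf{ok}=1$; and, for each input node, an always satisfied constraint involving only that bit. An \emph{occurrence} is a pair consisting of a constraint and a bit involved in it. A constraint has at most three occurrences, and a bit has between one and four.

Partition the constraints into \emph{rows}, and the bits into \emph{columns}, each with at most $N$ members. Do this so that, for each of the $k+r$ legs of $A_\gamma$, the input bits of the leg form one column, and their always satisfied constraints form one row. We need only $O(k\ell^3)$ rows and columns.

\smallskip\noindent\textit{The program.}
A \emph{cell} is the set of occurrences with a given row and a given column. There is one register for each nonempty cell, and its value assigns $0$ or $1$ to each occurrence in the cell. So $d=O(k^2\ell^6)$, and every alphabet has size at most $2^{3N}$.

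The program first reads the registers row by row, and checks that the constraints of each row are satisfied. It then reads them column by column, and checks that all occurrences of each bit agree. It accepts if every check succeeds.

The program has to remember only the current row or column, which has at most $4N$ occurrences, and whether a check has failed. So each layer has at most $2^{4N+1}$ nodes, and $m=O(d\,2^{7N})\le2^{8N}$.

\smallskip\noindent\textit{The substitution.}
The accepted inputs correspond bijectively to the inputs of $\mathcal D$ with $\mathsf{ok}=1$. For each leg, the register in the row and column of that leg holds exactly the value of the leg. In particular, $m\ge2^N$. Leave the variables of these $k+r$ registers untouched.

Fix $\gamma$. Designate one occurrence of the bit $\mathsf{sign}$ and one occurrence of each bit of the labeling. All of these lie in the other registers. For each other register $i$ and each $b\in\Sigma_i$, substitute for $x_{i,b}$ as follows. Use $0$ if $b$ disagrees with $\gamma$ on a designated occurrence. Otherwise use $-1$ if $b$ sets the designated occurrence of $\mathsf{sign}$ to $1$. In all remaining cases use $1$. By the definition of a description, $\Theta_{\cB_\ell}$ becomes $A_\gamma$.
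\end{proof}

Put $\cF_\ell=\cF(\cB_\ell)$. Since $\log4/\log6<0.78$, for large $\ell$ we have
\begin{equation}\label{eq:d}
d+2\le N^{0.8}\le(\log m)^{0.8}.
\end{equation}

\begin{corollary}\label{cor:size}
For large $\ell$ and $\cB=\cB_\ell$, every circuit $C$ as in Lemma~\ref{lem:extract}, over any field, has size at least $m^{(\log m)^{1/42}}+4$.
\end{corollary}
\begin{proof}
Let $s$ be the size of $C$. By Lemmas~\ref{lem:extract} and~\ref{lem:program}, every $A_\gamma$ has a circuit of size at most $3^{d+3}s$. Theorem~\ref{thm:hard} gives
\[
\log s\ge\frac N{16}\Big(\frac{12}{11}\Big)^{\ell/2}-O(d)=\frac{N^{1+\kappa}}{16}-o(N),
\qquad\text{where }\kappa=\frac{\log(12/11)}{2\log6}>0.024>\frac1{42}.
\]
The claim follows because $\log m\le8N$.
\end{proof}

\subsection{Derivations over fields}

\begin{proof}[Proof of Theorem~\ref{thm:field} (First main theorem)]
Parts (i) and (ii) follow from Lemma~\ref{lem:upper} and \eqref{eq:d}.

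For (iii), let $C_0$ be a derivation of $u$ from $\cF_\ell$ and any inert polynomials, such as the $(z^2-z)^2$. The circuit $C=y_*-C_0$ has four more nodes than $C_0$. It satisfies the hypotheses of Lemma~\ref{lem:extract} with $\lambda=1$. Apply Corollary~\ref{cor:size}.
\end{proof}

\subsection{Refutations modulo prime powers}

\begin{lemma}\label{lem:identity}
In an identity of $\Z/p^e$, the coefficient of every multilinear monomial of degree less than $e$ is divisible by $p$.
\end{lemma}
\begin{proof}
Let $P$ be an identity and let $S$ be a set of $j<e$ variables. For $S'\subseteq S$, let $p\mathbf 1_{S'}$ be the point with value $p$ on $S'$ and $0$ elsewhere. Then
\[
\sum_{S'\subseteq S}(-1)^{|S\setminus S'|}P(p\mathbf 1_{S'})=0 .
\]
By inclusion--exclusion, only the monomials whose set of variables is exactly $S$ contribute to the left side. The multilinear one contributes $p^j$ times its coefficient, and the others contribute multiples of $p^{j+1}$. Since $j+1\le e$, that coefficient is divisible by $p$.
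\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:ring} (Second main theorem)]
By Lemma~\ref{lem:upper}, $u$ can be derived from $\cF_\ell$ over $\Z$. Subtracting the axiom $u-p^{e-1}$ gives the nonzero constant $p^{e-1}$. So a refutation exists.

Let $\cG$ be a list of identities permitted by the theorem. By Lemma~\ref{lem:identity} and \eqref{eq:d}, their reductions modulo $p$ are inert. Let $C(\ov z,\ov y,y_*)$ be a refutation, where $y_*$ is the placeholder for $u-p^{e-1}$. Thus $C(\ov z,\ov0,0)=0$ and
\begin{equation}\label{eq:refute}
C(\ov z,\cF_\ell,\cG,u-p^{e-1})=\theta\qquad\text{for some nonzero }\theta\in\Z/p^e .
\end{equation}
Let $\lambda$ be the coefficient of the monomial $y_*$ in $C$.

Evaluate \eqref{eq:refute} at $\ov z=\ov0$. All of $\cF_\ell$ and $\cG$ vanish there, and $(p^{e-1})^2=0$. We get $\theta=-\lambda p^{e-1}$. Hence $p$ divides $\theta$, and $p$ does not divide $\lambda$.

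Now reduce the constants of $C$ modulo $p$. The identity \eqref{eq:refute} becomes $C(\ov z,\cF_\ell,\cG,u)=0$ over the field $\Z/p$, where $\lambda\ne0$. So the reduced circuit satisfies the hypotheses of Lemma~\ref{lem:extract}, and Corollary~\ref{cor:size} applies.
\end{proof}

\subsection{Conclusions}
The route suggested in \cite{LTW18}, of reducing a hard polynomial to every certificate of a statement, can be carried through even when commutators are free and the certificates are general circuits. The statements can be quadratic, with certificates of sublogarithmic degree.

Our argument depends on nilpotent elements. Lemma~\ref{lem:extract} examines a certificate in an infinitesimal neighborhood of a point where the axioms vanish. Over a field, the Boolean axioms leave no such neighborhood, and an unsatisfiable system has no such point. Superpolynomial bounds for general IPS refutations over a field, and for Frege proofs, remain open and appear to need a different idea.

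\begin{thebibliography}{FSTW21}
\small
\bibitem[Ale21]{Ale21} Y.~Alekseev. A lower bound for polynomial calculus with extension rule. In \emph{CCC}, 2021.
\bibitem[AGHT20]{AGHT20} Y.~Alekseev, D.~Grigoriev, E.~A.~Hirsch and I.~Tzameret. Semi-algebraic proofs, IPS lower bounds, and the $\tau$-conjecture: can a natural number be negative? In \emph{STOC}, 2020.
\bibitem[AW17]{AW17} J.~Alman and R.~Williams. Probabilistic rank and matrix rigidity. In \emph{STOC}, 2017.
\bibitem[AF22]{AF22} R.~Andrews and M.~A.~Forbes. Ideals, determinants, and straightening: proving and using lower bounds for polynomial ideals. In \emph{STOC}, 2022.
\bibitem[Bat68]{Bat68} K.~E.~Batcher. Sorting networks and their applications. In \emph{AFIPS Spring Joint Computer Conference}, 1968.
\bibitem[CR79]{CR79} S.~A.~Cook and R.~A.~Reckhow. The relative efficiency of propositional proof systems. \emph{J. Symbolic Logic}, 44:36--50, 1979.
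\bibitem[FSTW21]{FSTW21} M.~A.~Forbes, A.~Shpilka, I.~Tzameret and A.~Wigderson. Proof complexity lower bounds from algebraic circuit complexity. \emph{Theory of Computing}, 17, 2021.
\bibitem[GHT22]{GHT22} N.~Govindasamy, T.~Hakoniemi and I.~Tzameret. Simple hard instances for low-depth algebraic proofs. In \emph{FOCS}, 2022.
\bibitem[GP18]{GP18} J.~A.~Grochow and T.~Pitassi. Circuit complexity, proof complexity, and polynomial identity testing: the ideal proof system. \emph{J. ACM}, 65(6), 2018.
\bibitem[HLT26]{HLT26} T.~Hakoniemi, N.~Limaye and I.~Tzameret. Hard CNF instances for ideal proof systems. arXiv:2605.04544.
\bibitem[Hru24]{Hru24} P.~Hrube\v s. A subquadratic upper bound on sum-of-squares composition formulas. In \emph{CCC}, 2024.
\bibitem[LTW18]{LTW18} F.~Li, I.~Tzameret and Z.~Wang. Characterizing propositional proofs as noncommutative formulas. \emph{SIAM J. Comput.}, 47:1424--1462, 2018.
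\bibitem[Liu26]{Liu26} M.~Liu. Polynomial equivalence of Frege and noncommutative formula IPS over fixed finite fields. arXiv:2612.42419.
\bibitem[MM82]{MM82} E.~W.~Mayr and A.~R.~Meyer. The complexity of the word problems for commutative semigroups and polynomial ideals. \emph{Adv. Math.}, 46:305--329, 1982.
\bibitem[Nis91]{Nis91} N.~Nisan. Lower bounds for non-commutative computation. In \emph{STOC}, 1991.
\bibitem[NW96]{NW96} N.~Nisan and A.~Wigderson. Lower bounds on arithmetic circuits via partial derivatives. \emph{Comput. Complexity}, 6:217--234, 1996.
\bibitem[OAI26]{OAI26} OpenAI. Manuscripts on Euclidean prices and arithmetic circuit lower bounds, November 2026. Quoted through \cite{Raz26}, where the results used here are cited as OAI26a, Theorem~1.1, and OAI26b, Theorem~3.1.
\bibitem[Raz26]{Raz26} R.~Raz. Exponential lower bounds for non-commutative circuits. arXiv:2612.06725.
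\bibitem[ST21]{ST21} R.~Santhanam and I.~Tzameret. Iterated lower bound formulas: a diagonalization-based approach to proof complexity. In \emph{STOC}, 2021.
\end{thebibliography}

\end{document}
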